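\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\cX{\mathcal{X}}
\newcommand\cP{\mathcal{P}}
\newcommand\cW{\mathcal{W}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cE{\mathcal{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Op{\operatorname{Op}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dist{\operatorname{dist}}
\newcommand\ep{\epsilon}
\newcommand\jp[1]{\langle #1\rangle}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The Widom formula for slowly decaying potentials]{The Widom formula for Schr\"odinger operators with slowly decaying potentials}
\author{Claude}
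\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in dimension $d\geq 2$ the enhanced area law for the entanglement entropies of the Fermi gas, with Widom's coefficient, holds at almost every Fermi energy for every bounded potential which is $O(|x|^{-\alpha})$, $\alpha>1/2$. The Widom formula can fail for each $\alpha<1/2$. The main tool is a non-perturbative bound for the momentum transferred by a square integrable potential.
\end{abstract}

\maketitle

\section{Introduction and outline}
Our aim in this paper is to find the rate at which a potential has to decay in order to leave the leading term of the entanglement entropy of a Fermi gas unchanged. Let $H=-\Delta+V$ on $L^2(\RR^d)$, $d\geq 2$, with $V$ real and bounded, and let $P=1_{(-\infty,E)}(H)$ be the Fermi projection at an energy $E>0$. Let $\Lambda$ be a bounded domain with smooth boundary, and let $\chi$ be the indicator function of $L\Lambda$. The {\em Widom formula} is the statement that, as $L\to\infty$,
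\begin{equation}\label{eq:widom}
\tr u(\chi P\chi)=I(u)\,\Sigma(E,\Lambda)\,L^{d-1}\log L+o(L^{d-1}\log L)
\end{equation}
for test functions $u$ on $[0,1]$ vanishing at the endpoints, where
$$
I(u)=\frac1{4\pi^2}\int_0^1\frac{u(t)}{t(1-t)}\,dt,\qquad
\Sigma(E,\Lambda)=\frac{2|\partial\Lambda|}{\Gamma(\frac{d+1}2)}\Big(\frac E{4\pi}\Big)^{(d-1)/2}.
$$
For $u(t)=t(1-t)$ the left hand side is the variance of the number of particles in $L\Lambda$. For $u(t)=-t\log t-(1-t)\log(1-t)$ it is the entanglement entropy.

When $V=0$, formula \eqref{eq:widom} was conjectured by Widom \cite{Widom} and proved by Sobolev \cite{Sobolev}. Its relevance to entanglement was pointed out by Gioev and Klich \cite{GK}, and Leschke, Sobolev and Spitzer \cite{LSS} extended it to the non-smooth test functions giving the von Neumann and R\'enyi entropies. For compactly supported bounded $V$, M\"uller and Schulte first obtained upper and lower bounds of order $L^{d-1}\log L$ \cite{MS1}, and then \eqref{eq:widom} itself, at every $E>0$ and for a large class of test functions \cite{MS2}. These are the results closest to ours. As far as we know, \eqref{eq:widom} has been open in dimension $d\geq2$ for decaying potentials without compact support. Other work on the subject includes that of Pfirsch and Sobolev \cite{PS} on periodic potentials on the line, and that of Elgart, Pastur and Shcherbina \cite{EPS}, who show that Anderson localization removes the logarithm.

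For compactly supported $V$ one can compare $P$ with the free Fermi projection. This is not to be expected for slowly decaying $V$: already a smooth potential of size $|x|^{-\alpha}$, $\alpha<1$, moves about $L^{d-\alpha}$ of the states in $L\Lambda$ across the Fermi level, far more than the main term of \eqref{eq:widom}. Nor is there a limiting absorption principle to work with, since we assume nothing about derivatives of $V$. However, $\Sigma(E,\Lambda)$ is a flux, and it should only matter whether most particles near the Fermi surface keep their {\em momentum} for times up to $L$.

To see what to expect, let $p=-i\nabla$, and consider the commutator of $e^{-itH}$ with a translation $e^{iz\cdot p}$, at bounded energies. To lowest order in $V$ the square of its Hilbert--Schmidt norm is at most a constant times
\begin{equation}\label{eq:born}
t\int|\hat V(q)|^2\,\frac{|e^{iq\cdot z}-1|^2}{|q|}\,dq\leq Ct|z|\,\|V\|_{L^2}^2.
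\end{equation}
The first power of $t$ appears because a wave which has received the momentum $q$ separates from the unscattered wave with velocity $2q$. The degeneration of this mechanism at $q=0$ accounts for the factor $|q|^{-1}$. We show that the right hand side of \eqref{eq:born} bounds the full evolution, up to a factor $t^\ep$. For this we localize dyadically at $q=0$, and on each piece we measure the separation of the two waves at time $\tau$ in the unit $|q|\tau$. The errors made in propagating these localizations are commutators of the kind being estimated, but they enter through their square root, so the estimate improves itself.

Our main theorem is:

\begin{thm}\label{thm:main}
Let $d\geq2$, and suppose that $V$ is real, bounded, and that for some $\sigma>0$
\begin{equation}\label{eq:hyp}
\int_{|x|\leq R}V(x)^2\,dx\leq CR^{d-1-\sigma},\qquad R\geq 1.
\end{equation}
Then for almost every $E>0$ the formula \eqref{eq:widom} holds for all bounded smooth domains $\Lambda$ and all continuous $u$ such that $|u(t)|\leq C(t(1-t))^\gamma$ for some $\gamma>0$. If $\sigma>1$, this is true for every $E>0$.
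\end{thm}

\begin{rem}
The test functions include those of all R\'enyi entropies. If $|V|\leq C\jp x^{-\alpha}$, then \eqref{eq:hyp} holds when $\alpha>1/2$, and it holds with $\sigma>1$ when $\alpha>1$ and $d\geq3$. Up to the loss $\sigma$, \eqref{eq:hyp} is the condition in Simon's problem on absolutely continuous spectrum \cite{Simon21}. We neither use nor obtain information on the spectral type of $H$.
\end{rem}

The exponent $1/2$ cannot be lowered. We do not treat the endpoint.

\begin{thm}\label{thm:sharp}
Let $d\geq 2$ and $0<\alpha<1/2$. There is a real radial $V$ with $|V|\leq C\jp x^{-\alpha}$ such that \eqref{eq:widom}, with $\Lambda$ the unit ball and $u(t)=t(1-t)$, fails for almost every $E\in(0,2)$.
\end{thm}

The estimate described above requires no smallness, smoothness or randomness, and may be of independent interest. We write $\|\cdot\|_s$ for the Schatten (quasi-)norms.

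\begin{thm}\label{thm:momentum}
Let $V\in L^2\cap L^\infty$ be real, $\Pi=1_{(-\infty,E_0]}(H)$ and $\ep>0$. Then
$$
\|[e^{-itH},e^{iz\cdot p}]\Pi\|_2^2\leq C\jp z\jp t^{1+\ep}\|V\|_{L^2}^2,\qquad
\|[e^{-itH},p_j]\Pi\|_2^2\leq C\jp t^{1+\ep}\|V\|_{L^2}^2,
$$
with $C$ depending only on $d$, $\ep$, $E_0$ and a bound for $\|V\|_{L^\infty}$.
\end{thm}

On the line, reflection is controlled by $\|V\|_{L^2}^2$ through the trace formula used by Deift and Killip \cite{DK}. For weak random potentials, concentration of momentum at the scale given by the golden rule goes back to Schlag, Shubin and Wolff \cite{SSW}.

The paper is organized as follows. Section~\ref{sec:operator} collects standard facts about functions of $H$. In Section~\ref{sec:momentum} we prove Theorem~\ref{thm:momentum}. In Section~\ref{sec:density} we deduce a local Weyl law in energy windows as small as $1/L$. In Section~\ref{sec:traces} we prove Theorem~\ref{thm:main}, by showing that the length scales between $1$ and $L$ contribute as they do for $V=0$. Finally, Section~\ref{sec:slower} contains the proof of Theorem~\ref{thm:sharp}.

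\section{The operator}\label{sec:operator}
Let $H_0=p^2$, $H=H_0+V$ with $V$ real and bounded, and
$$
U(t)=e^{-itH},\qquad \Pi(E_0)=1_{(-\infty,E_0]}(H).
$$
The operator norm is $\|\cdot\|$, and Fourier transforms are normalized by $k(e)=\int\hat k(s)e^{ise}\,ds$. In this section and the next, constants depend on $V$ only through a bound for $\|V\|_{L^\infty}$.

\begin{lemma}\label{lemma:HS}
With $\Pi=\Pi(E_0)$ we have, for functions $F=F(x)$ and for $R\geq1$,
\begin{equation}\label{eq:HS}
\|F\Pi\|_2+\|Fp_j\Pi\|_2\leq C\|F\|_{L^2},\qquad \|1_{|x|\leq R}\Pi\|_1\leq CR^d.
\end{equation}
Suppose also that $V\in L^2$. If $I$ is a bounded interval, $I'$ is at positive distance from $I$, and $k$ is Lipschitz and supported in $I$, then
\begin{gather}
\|\jp p^21_{I'}(H_0)1_I(H)\|_2+\|1_{I'}(H)1_I(H_0)\|_2\leq C\|V\|_{L^2},\label{eq:gap}\\
\|k(H)-k(H_0)\|_2\leq C\|k'\|_{L^\infty}\|V\|_{L^2}.\label{eq:lip}
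\end{gather}
\end{lemma}

\begin{proof}
The operators $\Pi$ and $H\Pi$ are bounded from $L^2$ to $L^\infty$, and $1_Q\Pi$ is trace class, uniformly for unit cubes $Q$; see \cite{Simon82}. Hence $\Delta\Pi$, and so $p_j\Pi$, also map $L^2$ to $L^\infty$. This gives \eqref{eq:HS}. The remaining estimates are instances of the Hilbert--Schmidt bound for double operator integrals \cite{BS}. In \eqref{eq:gap} the kernel $(e-e')^{-1}$ acts on $V1_I(H)$, resp.\ $V1_I(H_0)$. In \eqref{eq:lip} the difference quotient of $k$ acts on $1_I(H)V+1_{\RR\setminus I}(H)V1_I(H_0)$.
\end{proof}

For a length scale $\ell\geq1$ we use the rescaled energy
$$
h=h_\ell=\ell(H-E).
$$

\begin{lemma}\label{lemma:local}
Let $k$ be smooth, constant near $-\infty$ and zero near $+\infty$. Then, for all $N$ and all measurable $A,B\subset\RR^d$,
\begin{equation}\label{eq:offdiag}
\|1_Ak(h)1_B\|\leq C_N\jp{\dist(A,B)/\ell}^{-N}.
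\end{equation}
If $\tilde h$ is defined by a bounded potential equal to $V$ within distance $r$ of $B$, then
\begin{equation}\label{eq:local}
\|(k(h)-k(\tilde h))1_B\|\leq C_N\,\ell\,\jp{r/\ell}^{-N}.
\end{equation}
\end{lemma}

\begin{proof}
For $k$ of compact support, insert the Combes--Thomas estimate
$$
\|1_A(H-\zeta)^{-1}1_B\|\leq C|\operatorname{Im}\zeta|^{-1}e^{-c|\operatorname{Im}\zeta|\dist(A,B)},
$$
valid for bounded $\zeta$, and the resolvent identity into the Helffer--Sj\"ostrand formula; cf.\ \cite{GeK}. In general $k(h_\ell)$ is a sum of compactly supported functions of the $h_{2^{-j}\ell}$, $1\leq 2^j\leq\ell$, because $H$ is bounded below.
\end{proof}

If $B$ lies in a ball of radius $L^C$, $\ell\leq L$, and the distances in Lemma~\ref{lemma:local} are at least $\ell L^\ep$, then the two operators are $O(L^{-\infty})$ in Hilbert--Schmidt norm as well. This follows from \eqref{eq:HS} and $\|T\|_2^2\leq\|T\|\|T\|_1$.

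We also need a rescaled distance to the boundary. Let $\varrho$ be smooth, positive in $\Lambda$, negative outside $\overline\Lambda$, equal to the signed distance near $\partial\Lambda$, and equal to $-|x|$ for large $x$. For $1\leq\ell\leq L$ put
$$
y=L\varrho(x/L)/\ell,\qquad\text{so that}\quad \chi=1_{y>0},\quad |\nabla y|\leq C/\ell.
$$
Applying \eqref{eq:offdiag} to the sets $\{j\leq y<j+1\}$, we get for all real $N$
\begin{equation}\label{eq:weights}
\|\jp y^Nk(h)\jp y^{-N}\|+\|\jp y^N[\chi,k(h)]\jp y^N\|\leq C_N.
\end{equation}

\section{Momentum transfer}\label{sec:momentum}
In this section $V\in L^2\cap L^\infty$. After a rotation we need only consider translations in the $x_1$ direction, but for the argument to close we have to include boosts. Thus let
$$
\cW(\kappa,z)=e^{i(\kappa x_1+zp_1)},\qquad
D(t;\kappa,z)=U(t)^*\cW(\kappa,z)U(t)-\cW(\kappa,z+2t\kappa).
$$
Then $D=0$ for $V=0$, and in general
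\begin{equation}\label{eq:duhamel}
D(t;\kappa,z)=\int_0^tU(s)^*\,i[V,\cW(\kappa,z(s))]\,U(s)\,ds,\qquad z(s)=z+2(t-s)\kappa.
\end{equation}

\begin{Def}
We call $\gamma>0$ {\em admissible} if for every $E_0$ there is $C$ such that
$$
\|D(t;\kappa,z)\Pi(E_0)\|_2^2\leq C\jp t^{1+\gamma}(1+|z|+|t\kappa|)\|V\|_{L^2}^2
$$
for all $t\geq0$, $|\kappa|\leq1$ and $z\in\RR$.
\end{Def}

By \eqref{eq:duhamel} and \eqref{eq:HS}, $\gamma=1$ is admissible.

On the Hilbert space of Hilbert--Schmidt operators consider
$$
\cX Y=[x_1,Y],\qquad \cP Y=[p_1,Y].
$$
On kernels $Y(x,x')$ these act as $x_1-x_1'$ and $-i(\partial_{x_1}+\partial_{x_1'})$. They are thus commuting self-adjoint operators, representing the separation and the relative momentum of two waves. If $\hat m\in L^1(\RR^2)$, then
\begin{equation}\label{eq:multiplier}
m(\cX,\cP)Y=\iint\hat m(\kappa,z)\,\cW(\kappa,z)Y\cW(\kappa,z)^*\,d\kappa\,dz.
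\end{equation}
Fix a function $\mu$ with $\mu(\xi)\asymp\jp\xi^{-2}$ and $\supp\hat\mu\subset[-1,1]$; for instance, convolve $\jp\xi^{-2}$ with a suitable non-negative band limited Schwartz function. Fix also real $\nu_0,\nu\in C_c^\infty(\RR)$, with $\nu$ supported in $1/2\leq|\xi|\leq2$, such that $\nu_0(\xi)^2+\sum_{j\geq0}\nu(2^{-j}\xi)^2=1$.

The main step is the following smoothing estimate. For $V=0$ it is a form of the familiar gain of half a derivative in bilinear estimates and for densities of operators; see \cite{PV,CHP}.

\begin{prop}\label{prop:smoothing}
Let $\gamma$ be admissible, and fix $E_1$, $q_0$ and an integer $n\geq1$. Suppose that $Y=\Pi(E_1)Y\Pi(E_1)$ is Hilbert--Schmidt, and let $Y(s)=U(s)YU(s)^*$. Then for $t\geq1$, $1/t\leq q\leq q_0$ and all $\xi_0,\kappa_0\in\RR$,
\begin{multline*}
q\int_0^t\Big\|\mu(\cX-\xi_0-2s\kappa_0)\,\nu\Big(\frac{\cP-\kappa_0}q\Big)Y(s)\Big\|_2^2\,ds\\
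\leq C\|Y\|_2^2+Cq^{-1}t^{1+\gamma+2/n}\|V\|_{L^2}^2\|Y\|^2.
\end{multline*}
\end{prop}

Before proving this, we show how it is used.

\begin{proof}[Proof of Theorem~\ref{thm:momentum}]
We claim that if $\gamma$ is admissible, then so is every number greater than $\gamma/2$. We may assume that $t\geq1$. Let $D=D(t;\kappa,z)$ and $r=1+|z|+2|t\kappa|$, so that $|z(s)|\leq r$ on $[0,t]$.

The operators $\cW(\kappa,\cdot)$ change the momentum by at most $1$. Hence, if $E_1$ is large in terms of $E_0$, \eqref{eq:gap} gives $\|(1-\Pi(E_1))D\Pi(E_0)\|_2\leq C\|V\|_{L^2}$. It remains to estimate
$$
Y=\Pi(E_1)D\Pi(E_0).
$$
This operator is Hilbert--Schmidt, and $\|Y\|\leq2$. By \eqref{eq:duhamel},
$$
\|Y\|_2^2=\int_0^t\tr\big(Y(s)^*B_s\Pi(E_1)\big)\,ds,
$$
where
$$
B_s=iF_s\cW(\kappa,z(s)),\qquad F_s(x)=V(x)-V(x+z(s)e_1).
$$
Let $a=a(p)$ be a real cutoff in $C_c^\infty$ equal to $1$ on a large ball. The Hilbert--Schmidt norms of $(1-a)\Pi(E_1)$, $B_s\Pi(E_1)$ and $aB_s$ are $O(\|V\|_{L^2})$. Therefore
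\begin{equation}\label{eq:pairing}
\|Y\|_2^2\leq\int_0^t|\tr(Y(s)^*aB_sa)|\,ds+Ct\|V\|_{L^2}^2.
\end{equation}

Now $(\cX+z)\cW(\kappa,z)=0$ and $(\cP-\kappa)\cW(\kappa,z)=0$. So on $aB_sa$ the operator $\cX+z(s)$ only differentiates the cutoffs $a$, while $\cP-\kappa$ acts as $-i\partial_1$ on $F_s$. It follows that
$$
\Big\|\jp{\cX+z(s)}^2\nu\Big(\frac{\cP-\kappa}q\Big)aB_sa\Big\|_2
\leq C\|\nu(p_1/q)F_s\|_{L^2}\leq C\min(1,qr)\|V\|_{L^2}.
$$
The left hand side vanishes when $q$ exceeds a constant $q_0$ determined by $a$. The same bound, with $q=1/t$, holds for $\nu_0$.

In \eqref{eq:pairing} insert
$$
1=\nu_0(t(\cP-\kappa))^2+\sum_{q}\nu((\cP-\kappa)/q)^2,\qquad q=2^j/t,\ j\geq0.
$$
The first term contributes at most $C\min(t,r)\|V\|_{L^2}\|Y\|_2$. To the others we apply the Cauchy--Schwarz inequality and Proposition~\ref{prop:smoothing}, with $\kappa_0=\kappa$ and $\xi_0=-z(0)$. They contribute at most
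$$
C\|V\|_{L^2}\sum_{q\leq q_0}\min(1,qr)\Big(\frac tq\Big)^{1/2}
\Big(\|Y\|_2+q^{-1/2}t^{(1+\gamma)/2+1/n}\|V\|_{L^2}\Big).
$$
Altogether,
$$
\|Y\|_2^2\leq C(rt)^{1/2}\|V\|_{L^2}\|Y\|_2+Cr\,t^{1+\gamma/2+1/n}\log(2t)\|V\|_{L^2}^2.
$$
Since $n$ is arbitrary, this proves the claim.

Starting from $\gamma=1$, we find in finitely many steps that any given $\ep>0$ is admissible. With $\kappa=0$ this is the first estimate of the theorem, whose left hand side is even in $t$. For the second, write $p_j=a_j(p)+(p_j-a_j(p))$, where $a_j\in C_c^\infty$ equals $p_j$ on a large ball. The first term is a superposition of translations with a Schwartz weight, and the second is handled by \eqref{eq:gap}.
\end{proof}

We now turn to the postponed proof.

\begin{proof}[Proof of Proposition~\ref{prop:smoothing}]
For $1/q\leq\tau\leq t$ let
$$
m_{\tau,s}(\cX,\cP)=\mu\Big(\frac{\cX-\xi_0-2s\kappa_0}{q\tau}\Big)\nu\Big(\frac{\cP-\kappa_0}q\Big),
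\qquad N_\tau(s)=\|m_{\tau,s}(\cX,\cP)Y(s)\|_2^2.
$$
We have to estimate $N_{1/q}$. We pass from $\tau=1/q$ to $\tau=t$ in $n$ steps of ratio $M=(qt)^{1/n}$.

Suppose that $M\tau\leq t$ and $0\leq s'\leq M\tau$, and let $m=m_{\tau,s+s'}$. Since $Y(s)=\Pi(E_1)Y(s)\Pi(E_1)$, formula \eqref{eq:multiplier} gives
\begin{multline*}
\big\|U(s')^*\big(m(\cX,\cP)Y(s+s')\big)U(s')-m(\cX+2s'\cP,\cP)Y(s)\big\|_2\\
\leq2\|Y\|\iint|\hat m(\kappa,z)|\,\|D(s';\kappa,z)\Pi(E_1)\|_2\,d\kappa\,dz.
\end{multline*}
Here $|\hat m(\kappa,z)|=q^2\tau|\hat\mu(q\tau\kappa)\hat\nu(qz)|$. On its support $|\kappa|\leq1$ and $|s'\kappa|\leq M/q$. As $\gamma$ is admissible, we obtain
\begin{equation}\label{eq:step}
N_\tau(s+s')\leq2\|m(\cX+2s'\cP,\cP)Y(s)\|_2^2+C(M\tau)^{1+\gamma}\frac Mq\|V\|_{L^2}^2\|Y\|^2.
\end{equation}

The multiplier on the right is $\mu(\xi+2\eta s'/\tau)\nu(\eta)$, where
$$
\xi=(\cX-\xi_0-2s\kappa_0)/(q\tau),\qquad \eta=(\cP-\kappa_0)/q.
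$$
For $1/2\leq|\eta|\leq2$ we have
\begin{equation}\label{eq:transversal}
\frac1\tau\int_0^{M\tau}\mu(\xi+2\eta s'/\tau)^2\,ds'\leq C\mu(\xi/M)^2,
\end{equation}
with $C$ {\em independent of $M$}. Indeed, the left hand side is always bounded, and it is at most $CM\xi^{-4}$ for $|\xi|\geq8M$.

Let $t\leq T\leq nt$. Integrate \eqref{eq:step} over $s'\in[0,M\tau]$ and $s\in[-T-M\tau,T]$, divide by $M\tau^2$, and use \eqref{eq:transversal}. The result is
$$
\frac1\tau\int_{-T}^TN_\tau(s)\,ds\leq\frac C{M\tau}\int_{-T-t}^{T+t}N_{M\tau}(s)\,ds
+CM^2q^{-1}t^{1+\gamma}\|V\|_{L^2}^2\|Y\|^2.
$$
We apply this $n$ times, starting with $\tau=1/q$ and $T=t$. Since $N_t(s)\leq C\|Y\|_2^2$ and $M\leq Ct^{1/n}$, the proposition follows.
\end{proof}

\section{Local density of states}\label{sec:density}
From now until Section~\ref{sec:slower} we assume \eqref{eq:hyp}. Let $V_R=1_{|x|\leq R}V$ and $H_R=H_0+V_R$. In this section $h=\ell(H_R-E)$, and
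$$
Q_M=1_{[-M,M]}(h).
$$

\begin{Def}
An energy $E>0$ is {\em regular} if there is $\sigma'>0$ such that for every integer $M\geq1$ and all powers of two $\ell$, $R$ with $1\leq\ell\leq R$,
\begin{equation}\label{eq:regular}
\int_0^1\!\!\int_{\RR^d}\jp z^{-d-2}\|[e^{ish},e^{iz\cdot p}]Q_M\|_2^2\,dz\,ds\leq C_MR^{d-1-\sigma'}.
\end{equation}
\end{Def}

\begin{lemma}\label{lemma:regular}
Almost every $E>0$ is regular. If $\sigma>1$, every $E>0$ is regular.
\end{lemma}

\begin{proof}
If $I$ is a bounded interval, then $\int_IQ_M\,dE\leq2M\ell^{-1}1_{(-\infty,E_0]}(H_R)$, with $E_0=\sup I+M$. By Theorem~\ref{thm:momentum} with $\ep=\sigma/4$, the integral over $I$ of the left hand side of \eqref{eq:regular} is thus at most $CR^{d-1-3\sigma/4}$. So the left hand side exceeds $R^{d-1-\sigma/2}$ only on a subset of $I$ of measure $O(R^{-\sigma/4})$. These measures are summable over $\ell$ and $R$, and the Borel--Cantelli lemma gives the first statement. Without integration in $E$, Theorem~\ref{thm:momentum} gives the bound $CR^{d-\sigma+\ep}$, which proves the second.
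\end{proof}

Fix a regular $E$. Given a large $L$, let $R$ be a power of two comparable to $L^{1+\ep_1}$. If $\ep_1>0$ and $\delta>0$ are small enough, then for all $1\leq\ell\leq L$ and $s\in\RR$,
\begin{equation}\label{eq:commute}
\|V_R\|_{L^2}^2\leq CL^{d-1-\delta},\qquad
\|[e^{ish},a(p)]Q_M\|_2^2\leq C\jp s^2L^{d-1-\delta},
\end{equation}
where $a$ is a Schwartz function or $a=p_j$. To see this, note that $\|[e^{ish},a(p)]Q_M\|_2$ is an even subadditive function of $s$, so it is bounded by $C\jp s$ times its norm in $L^2(0,1)$. Then write $a$ as a superposition of translations, use \eqref{eq:gap} in the case of $p_j$, and compare $\ell$ with the largest power of two not exceeding it.

We write $\rho[T](x)=T(x,x)$ for the diagonal of a kernel. We measure such functions in the norm
$$
\|g\|_{(\ell)}=\inf\big\{\|g_1\|_{L^\infty}+\ell^{-1}L^{1-d}\|g_2\|_{L^1}:\ g=g_1+g_2\big\},
$$
which is adapted to integration over a boundary layer of thickness $\ell$. It is translation invariant, monotone in $|g|$, and decreasing in $\ell$. Let
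$$
c_E(a)=(2\pi)^{-d}\,\frac1{2\sqrt E}\int_{|p|^2=E}a\,dS.
$$

\begin{prop}\label{prop:weyl}
Let $\psi\in C_c^\infty(\RR)$, and let $a\in C_c^\infty(\RR^d)$ or $a=1$. For $1\leq\ell\leq L$,
\begin{equation}\label{eq:weyl}
\Big\|\ell\rho[a(p)\psi(h)]-c_E(a)\int\psi\Big\|_{(\ell)}\leq C(\ell^{-1}+L^{-\delta/6}).
\end{equation}
In particular, for functions $F=F(x)$,
\begin{equation}\label{eq:count}
\|FQ_M\|_2^2\leq C\ell^{-1}\|F\|_{L^2}^2+C(\ell^{-1}+L^{-\delta/6})L^{d-1}\|F\|_{L^\infty}^2.
\end{equation}
\end{prop}

\begin{proof}
Let $n[T](x)=\int|T(x,x')|^2\,dx'$, so that $\int n[T]=\|T\|_2^2$. We have
$$
|\rho[T_1T_2^*]|\leq n[T_1]^{1/2}n[T_2]^{1/2}.
$$
Moreover, for Schwartz $a$ the function $n[a(p)T]$ is bounded by the convolution of $n[T]$ with a fixed integrable function.

First let $\ell\leq\ell_0=L^{\delta/6}$, and put $h^0=\ell(H_0-E)$. Then $\ell\rho[a(p)\psi(h^0)]$ is a constant, equal to $c_E(a)\int\psi+O(1/\ell)$. With $\tilde\psi\in C_c^\infty$ equal to $1$ on $\supp\psi$,
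$$
\psi(h)-\psi(h^0)=(\psi(h)-\psi(h^0))\tilde\psi(h)+\psi(h^0)(\tilde\psi(h)-\tilde\psi(h^0)).
$$
By Lemma~\ref{lemma:HS} the two diagonals therefore differ by at most $g^{1/2}$, where $\int g\leq C\ell^2L^{d-1-\delta}$. Since $\ell g^{1/2}\leq L^{-\delta/4}+L^{\delta/4}\ell^2g$, we get $\|\ell g^{1/2}\|_{(\ell)}\leq CL^{-\delta/4}$. This proves \eqref{eq:weyl} for $\ell\leq\ell_0$.

For larger $\ell$ we introduce the finite quantity
$$
K=\sup_{1\leq\ell\leq L}\|\ell\rho[1_{[-1,1]}(h_\ell)]\|_{(\ell)}.
$$
Let $\supp\psi\subset[-M,M]$ and $Q=Q_M$. For $\ell\geq\ell_0$ and $L$ large, $\|\ell n[Q]\|_{(\ell)}\leq MK$. Consequently, if $\|T\|_2^2\leq CL^{d-1-\delta}$, and $b$ is Schwartz or equal to $1$, then
\begin{equation}\label{eq:CS}
\|\ell\rho[TQ]\|_{(\ell)}+\|\ell\rho[b(p)QT]\|_{(\ell)}\leq CL^{-\delta/2}(1+K).
\end{equation}
By \eqref{eq:gap}, this applies to $T=a(p)\psi(h)$ when $a$ is bounded and vanishes near the sphere $|p|^2=E$. We may thus assume that $a\in C_c^\infty(\RR^d\setminus0)$, and write $a=\sum_j2p_ja_j$ with $a_j\in C_c^\infty$.

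Let $\phi(e)=e\psi(e)$, so that $\ell\partial_\ell(\ell\psi(h))=\ell\phi'(h)$. As $i[h,x_j]=2\ell p_j$, we have
$$
i[\phi(h),x_j]=2\ell\big(p_j\phi'(h)+\cE_j\big),
$$
where
$$
\cE_j=\int\widehat{\phi'}(s)\int_0^1\big(e^{i\theta sh}p_je^{-i\theta sh}-p_j\big)e^{ish}\,d\theta\,ds.
$$
The first formula shows that $(1-Q)\cE_j(1-Q)=0$. The second, with \eqref{eq:commute}, shows that $\|\cE_jQ\|_2^2+\|Q\cE_j\|_2^2\leq CL^{d-1-\delta}$. The kernel of $[a_j(p)\phi(h),x_j]$ vanishes on the diagonal. Summing over $j$, we find
$$
\ell\partial_\ell\big(\ell\rho[a(p)\psi(h)]\big)=-\sum_j\rho[(\partial_ja_j)(p)\phi(h)]-2\ell\sum_j\rho[a_j(p)\cE_j].
$$
By \eqref{eq:CS} the right hand side has norm at most $C(1+K)(\ell^{-1}+L^{-\delta/2})$. Integration against $d\ell/\ell$, starting at $\ell_0$, gives \eqref{eq:weyl} for $\ell\geq\ell_0$ with $C(1+K)L^{-\delta/6}$ on the right.

Now take $a=1$ and $\psi\geq1_{[-1,1]}$. We get $K\leq C+C(1+K)L^{-\delta/6}$, so $K$ is bounded for large $L$. This proves \eqref{eq:weyl}. The choice $a=1$, $\psi\geq1_{[-M,M]}$ gives \eqref{eq:count}.
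\end{proof}

\section{Boundary traces}\label{sec:traces}
We keep the regular energy $E$ and the choice of $R$. Fix a smooth $f$ with values in $[0,1]$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. For integers $m\geq2$ let
$$
S_m(\ell)=\tr\big((\chi f(h_\ell)\chi)^m-\chi f(h_\ell)^m\chi\big).
$$
Here $h_\ell$ may be defined by $H$, $H_R$ or $H_0$. The main point is that all scales contribute equally, and independently of the potential:

\begin{prop}\label{prop:scale}
There is a constant $c_m=c_m(E,\Lambda)$ such that, both for $H_R$ and for $H_0$,
$$
L^{1-d}\,\ell S_m'(\ell)\to c_m\qquad\text{as}\quad \ell\to\infty,\ L/\ell\to\infty.
$$
Moreover, $|\ell S_m'(\ell)|\leq CL^{d-1}$ for all $1\leq\ell\leq L$.
\end{prop}

We prove this at the end of the section, and first deduce the main theorem. As in \cite{LSS}, the passage from polynomials to general test functions rests on a bound in Schatten quasi-norms.

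\begin{lemma}\label{lemma:schatten}
Let $\psi\in C_c^\infty(\RR)$, and let $s=4/n$ with $n\geq4$ an integer. For each of $H$, $H_R$, $H_0$, for $N$ large and for $1\leq\ell\leq L$,
\begin{equation}\label{eq:schatten}
\|\jp y^{-N}\psi(h)\|_2^2+\|\jp y^{-N}\psi(h)\|_s^s+\|[\chi,\psi(h)]\|_s^s\leq CL^{d-1}.
\end{equation}
Furthermore, $\|[\chi,P]\|_s^s\leq CL^{d-1}\log L$.
\end{lemma}

\begin{proof}
For $H_R$ and $H_0$ the Hilbert--Schmidt bound follows from \eqref{eq:count}. For $H$, use Lemma~\ref{lemma:local} in $|x|\leq R/2$. In $|x|>R/2$ use \eqref{eq:HS}, which gives the bound $CR^d(L/R)^{2N}$. So the Hilbert--Schmidt bound holds for some $N=2N_0$.

Let $\tilde\psi\in C_c^\infty$ be real and equal to $1$ on $\supp\psi$. Complex interpolation with \eqref{eq:weights} shows that the operators
$$
T_j=\jp y^{-jN_0}\tilde\psi(h)\jp y^{(j-1)N_0}
$$
satisfy $\|T_j\|_4^4\leq CL^{d-1}$. Since $\jp y^{-nN_0}\psi(h)=T_n\cdots T_1\psi(h)$, H\"older's inequality bounds the second term of \eqref{eq:schatten}. The bound for the third follows from \eqref{eq:weights} and
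$$
[\chi,\psi(h)]=[\chi,\tilde\psi(h)]\psi(h)+\tilde\psi(h)[\chi,\psi(h)].
$$

Finally, $f(h_L)$ is a sum of $O(\log L)$ operators $\psi(h_\ell)$ with $\ell=2^{-j}L\geq1$. Here $\psi=f(2\,\cdot)-f$, except in one term with $\ell<2$, where we use that $H$ is bounded below. The remainder $P-f(h_L)$ is a bounded function of $h_L$ supported in $[-1,1]$. As $y$ is bounded on $L\Lambda$ when $\ell=L$, its commutator with $\chi$ is controlled by the second term of \eqref{eq:schatten}. The subadditivity of $\|\cdot\|_s^s$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lemma:regular} it suffices to treat regular $E$. Lemma~\ref{lemma:schatten} gives $\|\chi 1_{[-1,1]}(h_L)\|_2^2\leq CL^{d-1}$. Hence
$$
\tr\big((\chi P\chi)^m-\chi P\chi\big)=S_m(L)+O(L^{d-1}),
$$
with $S_m$ defined by $H$. By Lemma~\ref{lemma:local}, replacing $H$ by $H_R$ changes $S_m(L)$ by $O(L^{-\infty})$. Next, $|S_m(1)|\leq C\|[\chi,f(h_1)]\|_1\leq CL^{d-1}$. Integrating Proposition~\ref{prop:scale} in $\ell$, we obtain
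$$
\tr\big((\chi P\chi)^m-\chi P\chi\big)=c_mL^{d-1}\log L+o(L^{d-1}\log L),
$$
and the same formula for $V=0$. By Sobolev's theorem \cite{Sobolev}, \eqref{eq:widom} holds for $V=0$ and polynomial $u$. Thus $c_m=I(t^m-t)\Sigma(E,\Lambda)$, and \eqref{eq:widom} holds for $H$ and all polynomials vanishing at $0$ and $1$.

Let $u$ be as in the theorem, and choose $s=4/n\leq\min(\gamma,1)$. For each $\ep>0$ there is such a polynomial $w$ with $|u-w|\leq\ep(t(1-t))^{s/2}$. To find it, cut $u$ off near the endpoints, divide by $t(1-t)$, and approximate uniformly. Then $|I(u-w)|\leq C\ep$. Since $\chi P\chi(1-\chi P\chi)=|(1-\chi)P\chi|^2$, we also have
$$
|\tr(u-w)(\chi P\chi)|\leq\ep\|[\chi,P]\|_s^s\leq C\ep L^{d-1}\log L.
$$
Letting $\ep\to0$ proves the theorem.
\end{proof}

It remains to analyze a single scale.

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
Write $f$ for $f(h)$, let $\varphi(e)=ef'(e)$, and take a real $\tilde\varphi\in C_c^\infty$ equal to $1$ on $[-1,1]$. Then
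$$
\ell S_m'(\ell)=m\tr\big(\tilde\varphi(h)Z\varphi(h)\big),
$$
where
$$
Z=\chi(f\chi)^{m-1}-f^{m-1}\chi=\sum_{j=0}^{m-2}f^j[\chi,f]\chi(f\chi)^{m-2-j}.
$$
By \eqref{eq:weights}, $\jp y^NZ\jp y^N$ is uniformly bounded for every $N$. With \eqref{eq:schatten} this proves the uniform bound. It also shows that, if $g\in C_c^\infty(\RR)$ is real and equals $1$ near $0$, then replacing $Z$ by $g(y/K)Zg(y/K)$ changes the trace by $O(L^{d-1}/K)$.

Now take any sequence of parameters with $\ell\to\infty$ and $L/\ell\to\infty$, and for each of its terms choose one of $H_R$, $H_0$. It suffices to show that, for real $g\in C_c^\infty(\RR)$,
\begin{equation}\label{eq:word}
L^{1-d}\tr\big((g(y)\tilde\varphi(h))^*\,Zg(y)\varphi(h)\big)
\end{equation}
converges. Indeed, interlacing two sequences then shows that the limit is independent of all choices.

For a sequence of operators $T$ let
$$
\tn T=\limsup L^{(1-d)/2}\|T\|_2,
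$$
and write $T\equiv T'$ if $\tn{T-T'}=0$. By \eqref{eq:commute} and \eqref{eq:gap}, for $a$ and $\psi$ in $C_c^\infty$,
\begin{equation}\label{eq:null}
[a(p),\psi(h)]\equiv0,\qquad [a(p),e^{ish}]\psi(h)\equiv0,\qquad \jp p(1-a_0(p))\psi(h)\equiv0,
\end{equation}
where $a_0\in C_c^\infty$ is any function equal to $1$ near $|p|^2=E$.

For $b\in C_c^\infty(\RR\times\RR^d\times\RR^d)$ let $\Op(b)$ be the left quantization of $b(y,x/L,p)$. A Fourier series in $p$ writes it as a rapidly convergent sum of products $G(x)a(p)$, in which $G$ is a smooth compactly supported function of $(y,x/L)$. Each $a(p)$ is a superposition of translations. Hence \eqref{eq:count} bounds $L^{(1-d)/2}\|\Op(b)\psi(h)\|_2$ by a $C^N$ norm of $b$, for $b$ with support in a fixed compact set. Let $\cJ$ be the closure, with respect to $\tn\cdot$, of the span of the sequences $\Op(b)\psi(h)$. By \eqref{eq:null} it contains $g(y)\varphi(h)$ and $g(y)\tilde\varphi(h)$. The convergence of \eqref{eq:word} is therefore a consequence of the following three facts.

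{\em First, $L^{1-d}\tr(T^*T')$ converges for $T,T'\in\cJ$.} We may take $T=Ga(p)\psi(h)$ and $T'=G'a'(p)\psi'(h)$; the primes here are labels. By \eqref{eq:null} and the Cauchy--Schwarz inequality,
$$
\tr(T^*T')=\int\overline GG'\,\rho[(\overline aa')(p)(\overline\psi\psi')(h)]\,dx+o(L^{d-1}).
$$
Now apply \eqref{eq:weyl}, noting that $\ell^{-1}L^{1-d}\int\overline GG'\,dx$ converges to an integral over $\RR\times\partial\Lambda$.

{\em Second, $\chi\cJ\subset\cJ$.} Let $g_\theta(y)$ be smooth, with values in $[0,1]$, and equal to $\chi$ for $|y|\geq\theta$. Then $g_\theta(y)\Op(b)=\Op(g_\theta b)$, while \eqref{eq:count} gives
$$
\tn{(\chi-g_\theta(y))\Op(b)\psi(h)}^2\leq C\theta.
$$

{\em Third, $f(h)\cJ\subset\cJ$.} Write $A(s)=e^{ish}Ae^{-ish}$. On symbols $b(y,x',p)$ let
$$
\cD=2\nabla\varrho(x')\cdot p\;\partial_y,\qquad b_s(y,x',p)=b(y+2s\nabla\varrho(x')\cdot p,x',p).
$$
We claim that
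\begin{equation}\label{eq:transport}
\Op(b)(s)\psi(h)\equiv\Op(b)\psi(h)+\int_0^s\Op(\cD b)(s')\psi(h)\,ds'.
\end{equation}
It suffices to check this for $\Op(b)=Ga(p)$. By \eqref{eq:null} the left hand side is then equivalent to $G(s)\psi(h)a(p)$. We have
$$
i[h,G]=2\ell\nabla G\cdot p-i\ell\Delta G,
$$
where $\ell\nabla G=(\partial_yG)\nabla\varrho(x/L)+O(\ell/L)$ and $\ell\Delta G=O(1/\ell)$. The errors are supported in $|y|\leq C$, so they are negligible by \eqref{eq:count} and \eqref{eq:null}. Using \eqref{eq:null} to move $a(p)$ back gives \eqref{eq:transport}.

Applying \eqref{eq:transport} twice and comparing with the Taylor expansion of $b_\theta$, we get
$$
\tn{(\Op(b)(\theta)-\Op(b_\theta))\psi(h)}\leq C\theta^2,\qquad|\theta|\leq1,
$$
uniformly for $b$ in bounded subsets of $C_c^\infty$. Divide $[0,s]$ into steps of length $\theta$ and let $\theta\to0$. This yields
\begin{equation}\label{eq:egorov}
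e^{ish}\Op(b)\psi(h)\equiv\Op(b_s)\,e^{ish}\psi(h).
\end{equation}
The right hand side belongs to $\cJ$. In the normalized Hilbert--Schmidt norm it is locally Lipschitz in $s$, uniformly along the sequence. By dominated convergence and approximation by Riemann sums, $k(h)\cJ\subset\cJ$ for $k\in C_c^\infty$. If $k(0)=1$, then \eqref{eq:egorov} also shows that $k(h/K)T\to T$ in $\cJ$ as $K\to\infty$. Hence $f(h)T=\lim_Kf(h)k(h/K)T$ lies in $\cJ$, which completes the proof.
\end{proof}

\section{Slower decay}\label{sec:slower}
We now prove Theorem~\ref{thm:sharp}. The potential consists of spherical Bragg mirrors. A periodic potential of size $\lambda$ reflects an energy interval of length about $\lambda$ within a distance slightly larger than $1/\lambda$. So a stack of thickness slightly larger than $\lambda^{-2}$ reflects all bounded energies, and for $\lambda=L^{-\alpha}$, $\alpha<1/2$, this thickness is much less than $L$.

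\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Choose $\ep>0$ and $\beta$ with $2\alpha+\ep<\beta<1$. The first gap of the Mathieu operator $-\partial_r^2+2\lambda\cos(2kr)$ has endpoints $k^2\pm\lambda+O(\lambda^2/k^2)$. Fix $K$ so that this gap contains $[k^2-\lambda/2,k^2+\lambda/2]$ whenever $k^2\geq K\lambda$. For each large $L=4^n$ let
$$
\lambda=L^{-\alpha},\quad w=L^{\alpha+\ep},\quad r_j=L+L^\beta+jw,\quad k_j^2=(K+j/8)\lambda,\quad 0\leq j\leq J,
$$
where $J$ is the first index with $k_J^2\geq4$. The intervals $A_j=[r_j,r_j+w]$ lie in $[L+L^\beta,L+2L^\beta]$. With $r=|x|$, set $V=(K+2)\lambda$ on $A_0$, and $V=2\lambda\cos(2k_jr)$ on $A_j$, $j\geq1$. Set $V=0$ outside all these shells. Then $|V|\leq C\jp x^{-\alpha}$.

Let $\Pi=\Pi(3)$ and $\Gamma(t)=\|[U(t),\chi]\Pi\|_2^2$. We claim that, for $L=4^n$,
\begin{equation}\label{eq:crossing}
\Gamma(t)\leq CL^{d-1}\min(t,L^\beta)\quad(1\leq t\leq L),\qquad \Gamma(t)\leq CL^d\quad(t\geq L).
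\end{equation}
The last bound is immediate from \eqref{eq:HS}. For the others we use that, for smooth $g$ and any orthogonal projection $Q\leq\Pi$ commuting with $H$,
\begin{equation}\label{eq:smoothstep}
\|[U(t),\chi]Q\|_2\leq2\|(\chi-g)Q\|_2+t\|[H,g]Q\|_2.
\end{equation}
Taking $Q=\Pi$, and for $g$ a smoothing of $\chi$ at scale $t$, gives $\Gamma(t)\leq CL^{d-1}t$.

For the bound $CL^{d-1+\beta}$, decompose $H$ into partial waves $H'=-\partial_r^2+c/r^2+V$, $c\geq-1/4$. Decompose $\Pi$ further into spectral projections $Q$ of the $H'$ for intervals of length at most $\lambda/4$. Fix one such $Q$, and let $e\leq3$ be the center of its interval. Let $j$ be the first index with $e-c/r_j^2\leq k_j^2$. Note that $w/L=o(\lambda)$. If $j=0$, then $V+c/r^2-e\geq\lambda$ on $A_0$. If $j\geq1$, then $|e-c/r^2-k_j^2|\leq\lambda/8+o(\lambda)$ on $A_j$. In both cases
$$
\|(H'-e)v\|\geq\tfrac13\lambda\|v\|\qquad\text{for}\ v\in C_c^\infty(A_j).
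$$

Let $\theta,\tilde\theta$ be cutoffs in $A_j$ varying on the scale $w$, with $\tilde\theta=1$ within a distance comparable to $w$ of $\supp\theta$. The potential of $H'$ is bounded below on $A_j$, uniformly in $c$. So integration by parts gives $\|[H',\theta]Q\|_2\leq Cw^{-1}\|\tilde\theta Q\|_2$, and therefore
$$
\tfrac13\lambda\|\theta Q\|_2\leq\tfrac18\lambda\|\theta Q\|_2+Cw^{-1}\|\tilde\theta Q\|_2.
$$
Since $\lambda w=L^\ep$, iteration with nested cutoffs gains any power of $L$. Hence, if $g$ is a smooth radial step from $1$ to $0$ in the middle third of $A_j$, then
$$
\|[H',g]Q\|_2\leq C_NL^{-N}\|1_{A_j}Q\|_2.
$$
By \eqref{eq:smoothstep}, $\|[U(t),\chi]Q\|_2\leq C\|1_{L\leq r\leq L+2L^\beta}Q\|_2$ for $t\leq L$. Summing the squares over $Q$ and using \eqref{eq:HS} proves \eqref{eq:crossing}.

Now let $\ell=L^{\beta'}$ with $0<\beta'<\beta$, and write $P=f(h_\ell)+\zeta(h_\ell)$, with $f$ as in Section~\ref{sec:traces}. The function $\zeta$ has bounded variation and support in $[-1,1]$, so
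\begin{align*}
\int|\zeta(\ell(e-E))-\zeta(\ell(e'-E))|^2\,dE&\leq C\min(|e-e'|,1/\ell)\\
&\leq C\int_\ell^\infty|e^{it(e-e')}-1|^2\,\frac{dt}{t^2}.
\end{align*}
Integrate this against the joint spectral measure of the Hilbert--Schmidt operator $\chi\Pi$ for left and right multiplication by $H$. For $E<2$ we have $\|[\zeta(h_\ell),\chi]\|_2^2\leq2\|[\zeta(h_\ell),\chi]\Pi\|_2^2$. Thus \eqref{eq:crossing} gives
\begin{equation}\label{eq:longscales}
\int_0^2\|[\zeta(h_\ell),\chi]\|_2^2\,dE\leq C\int_\ell^\infty\Gamma(t)\,\frac{dt}{t^2}\leq CL^{d-1}\big(1+(\beta-\beta')\log L\big),
\end{equation}
with $C$ independent of $\beta'$.

On the other hand, $V$ vanishes within distance $L^\beta$ of the sphere $r=L$. By Lemma~\ref{lemma:local}, $\frac12\|[f(h_\ell),\chi]\|_2^2$ differs by $O(L^{-\infty})$ from its value for $H_0$, which is $-S_2(\ell)$. By Proposition~\ref{prop:scale} for $H_0$, and the value of $c_2$ found above,
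\begin{equation}\label{eq:shortscales}
\tfrac12\|[f(h_\ell),\chi]\|_2^2=(\beta'+o(1))\,I(u)\Sigma(E,\Lambda)L^{d-1}\log L,\qquad u(t)=t(1-t).
\end{equation}
Finally, $\tr u(\chi P\chi)=\frac12\|[P,\chi]\|_2^2$. Combining \eqref{eq:longscales} and \eqref{eq:shortscales}, and letting $\beta'\uparrow\beta$, we see that along $L=4^n$
$$
\frac{\tr u(\chi P\chi)}{L^{d-1}\log L}\to\beta\,I(u)\Sigma(E,\Lambda)
$$
in measure on $(0,2)$. A subsequence converges almost everywhere. Since $\beta<1$, \eqref{eq:widom} fails for almost every $E\in(0,2)$.
\end{proof}

\end{document}
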